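\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\Tao}{S_6^{(0)}}

\begin{document}

\title[Complex Hadamard matrices of order 6]{The complex Hadamard matrices of order 6 form a four-sphere and a point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The space of equivalence classes of complex Hadamard matrices of order 6 is shown to be homeomorphic to the disjoint union of a four-dimensional sphere and a point. Each hemisphere is a product of two triangles, and Karlsson's three-parameter family makes up exactly four of its six facets. Apart from the isolated class, the dephased matrices form a smooth manifold, and all of them have defect 4.
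\end{abstract}
\maketitle

\section{Introduction}

Up to equivalence, the complex Hadamard matrices of orders 2, 3 and 5 are unique, and those of order 4 form an arc \cite{Haagerup}. In order 6 there is the isolated matrix $\Tao$ \cite{Tao,TZ}, and there is Karlsson's three-parameter family, which consists of all matrices with a $2\times2$ Hadamard submatrix \cite{K1,K2}. A fourth parameter was predicted from defect calculations and numerical work \cite{Bengtsson,Skinner}. Sz\"oll\H{o}si gave a construction that starts from a $3\times3$ corner \cite{Sz}, and Bondal and Zhdanovskiy proved that a four-dimensional family exists \cite{BZ1}. Recently, C\'ardenes Wuttig and Tindall showed that every matrix can be recovered from one of its corners \cite{CT1}, and that the classes other than that of $\Tao$ form a connected space \cite{CT2}. Their reconstruction assigns many corners to the same class, and it does not tell which space this is.

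The space is identified below: it is a four-sphere (Theorem \ref{thm:main}). Complex conjugation is the reflection in an equator, and this equator consists of Karlsson's family and two further three-parameter families. The classes left out by Karlsson's theorem, other than that of $\Tao$, form a single copy of $\mathbb R^4$. The underlying observation is that the $H_2$-reducible matrices are fixed by reflections, which tile the set of dephased matrices with copies of one cell.

The argument requires that this set be smooth at every point, and that any three orthogonal rows can be completed. These facts are proved in Sections \ref{sec:three} and \ref{sec:completion}. They overlap with the connectedness and reconstruction theorems of \cite{CT2}, but the proofs are different, and no part of the paper relies on computer calculation. The invariant used in Section \ref{sec:completion} and the symplectic point of view are due to Bondal and Zhdanovskiy \cite{BZ1,BZ2}.

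\section{Preliminaries}

A vector or matrix is \emph{flat} if all its entries have modulus one. A flat $6\times6$ matrix $H$ is Hadamard if $HH^\dagger=6E$, where $E$ denotes a unit matrix. Two such matrices are equivalent if they differ by permutations of rows and columns, and by phase factors in rows and columns. Unless otherwise stated the phase factors are ignored, so that a matrix is identified with its dephased form. The \emph{defect} of $H$ is the dimension of the space of first order variations of the dephased form that preserve flatness and orthogonality.

With $\omega=e^{2\pi i/3}$, let $F=(\omega^{ka})_{k,a\in\mathbb Z_3}$ and
\[
\Tao=\begin{pmatrix}
1&1&1&1&1&1\\
1&1&\omega&\omega&\omega^2&\omega^2\\
1&\omega&1&\omega^2&\omega^2&\omega\\
1&\omega&\omega^2&1&\omega&\omega^2\\
1&\omega^2&\omega^2&\omega&1&\omega\\
1&\omega^2&\omega&\omega^2&\omega&1
\end{pmatrix}.
\]
This matrix is symmetric, equivalent to its conjugate, and isolated among dephased Hadamard matrices \cite{TZ}. The set $M$ of dephased Hadamard matrices not equivalent to $\Tao$ is therefore compact. The group
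\[
\Gamma=\Sym_6\times\Sym_6\times\mathbb Z_2
\]
acts on $M$ by permuting rows, permuting columns and conjugating. The elements that involve conjugation are called \emph{antilinear}.

A \emph{hexagon} is a flat vector in $\mathbb C^6$ with sum zero. The entrywise ratio of two rows, or of two columns, of a Hadamard matrix is a hexagon. The two rows or columns are a \emph{real pair} if their ratio takes only two values, which are then opposite and occur three times each. Four unit numbers with sum zero form two opposite pairs, so a hexagon with two opposite entries consists of three opposite pairs.

Let $K\subset M$ be the set of $H_2$-reducible matrices. These are the matrices with a $2\times2$ Hadamard submatrix, that is, with two opposite entries in some ratio of rows.

\begin{thm}[Karlsson \cite{K1,K2}]\label{thm:K}
Every matrix in $K$ is equivalent to a member of a three-parameter family of the form
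\[
\begin{pmatrix}
F_2&Z_1&Z_2\\
Z_3&\frac12Z_3AZ_1&\frac12Z_3BZ_2\\[2pt]
Z_4&\frac12Z_4BZ_1&\frac12Z_4AZ_2
\end{pmatrix},
\]
where all nine blocks are Hadamard matrices of order 2, and where $\det F_2=\det A=\det B=-2$.
\end{thm}

\begin{cor}\label{cor:K}
$K$ is a finite union of sets $K_g$, each of which is open and closed in the fixed point set of an antilinear involution $g\in\Gamma$ that moves every row and every column.
\end{cor}

\begin{proof}
A Hadamard block $b$ of order 2 satisfies $\bar b=(2/\det b)\,\epsilon b\epsilon^{-1}$, with $\epsilon=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. In Theorem \ref{thm:K}, the nine determinants form a matrix of rank one. Hence the matrix is fixed by the element $g$ that conjugates and interchanges the two rows and the two columns of every block.

Let $t$ be the column permutation of $g$. For any matrix fixed by $g$, the ratio $u$ of two rows interchanged by $g$ satisfies $u\circ t=\pm u$, and the sign is locally constant. Let $K_g$ be the part of the fixed point set where the sign is negative for some such pair of rows. Then $K_g\subset K$, and the sets $K_g$ for all conjugates of $g$ cover $K$.
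\end{proof}

\section{The constraints on three rows}\label{sec:three}

A \emph{triple} is a flat $3\times6$ matrix $Y$ with orthogonal rows. Its columns are denoted $p_j$, and $X$ is the compact set of dephased triples. A triple is \emph{regular} if the six real orthogonality constraints have independent differentials. The regular triples form a real analytic manifold $X^\circ$ of dimension $10-6=4$.

A triple is \emph{split} if it is equivalent to $(F\,|\,DF)$, with $D=\operatorname{diag}(d_0,d_1,d_2)$ unitary. Write $\lambda_k=d_k/d_{k+1}$. If the $\lambda_k$ are all equal, the triple is equivalent to $(F\,|\,F)$.

\begin{lem}\label{lem:split}
If the six matrices $p_jp_j^\dagger$ are linearly dependent, $Y$ is split.
\end{lem}

\begin{proof}
Since $\sum_l p_lp_l^\dagger=6E$, one has $\sum_{l\ne j}|p_j^\dagger p_l|^2=9$ for each $j$. For real $w_j$, therefore,
\[
\operatorname{tr}\Big(\sum_jw_jp_jp_j^\dagger\Big)^2=\sum_{j<l}|p_j^\dagger p_l|^2(w_j+w_l)^2 .
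\]
Suppose that this vanishes and that some $w_j$ equals $c\neq0$. Let $J_\pm$ be the set of columns with $w_j=\pm c$. A column in $J_\pm$ is orthogonal to every other column outside $J_\mp$. Summing $|p_j^\dagger p_l|^2$ over $J_+\times J_-$ shows that the two sets have the same size. If this size is three, $Y$ consists of two Hadamard matrices of order 3, and is split.

Otherwise two columns are proportional: those in $J_+\cup J_-$ if the size is one, and the two remaining ones if it is two. Normalize them to $(1,1,1)^T$. The other four columns are orthogonal to them, and are thus multiples of the other two columns of $F$. Each occurs twice, so that $Y\sim(F\,|\,F)$.
\end{proof}

\begin{prop}\label{prop:regular}
A triple fails to be regular if, and only if, it has a real pair of rows or is equivalent to $(F\,|\,F)$. A regular triple is rigid, in the sense that its only first order variations within its own row space are changes of row phases.
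\end{prop}

\begin{proof}
A relation between the differentials is a Hermitian matrix $C\ne0$ with zero diagonal such that every $p_j$ is a critical point of $p^\dagger Cp$ on the torus of flat vectors. This means that $p_j^\dagger[\Delta,C]p_j=0$ for all real diagonal $\Delta$.

If $C$ has only one nonzero entry above the diagonal, the condition says that two rows are a real pair. Otherwise the matrices $i[\Delta,C]$ span a plane. Together with the traceless diagonal matrices, they span a four-dimensional space orthogonal to all $p_jp_j^\dagger$. By Lemma \ref{lem:split}, one may then take $Y=(F\,|\,DF)$. Write $p^\dagger Cp=\re\sum_k\gamma_kp^{(k)}\bar p^{(k+1)}$. A point is critical when the three terms of the sum have equal imaginary parts. The columns of $F$ are all critical precisely when the $\gamma_k$ are equal, and those of $DF$ precisely when the $\gamma_k\lambda_k$ are equal. So $C$ exists precisely when the $\lambda_k$ are equal.

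A variation within the row space that preserves $YY^\dagger$ has the form $iCY$, with $C$ Hermitian. It preserves flatness only if every column is a critical point of $p^\dagger Cp$. For a regular triple, $C$ must then be diagonal.
\end{proof}

\begin{lem}\label{lem:real}
A Hadamard matrix with a real pair of rows is equivalent to
\begin{equation}\label{eq:fourier}
\begin{pmatrix}F&DF\\F&-DF\end{pmatrix},
\end{equation}
the given pair being one of the three real pairs displayed. Every triple that is not regular can be completed to a matrix of this kind.
\end{lem}

\begin{proof}
Normalize the pair to $(1,1,1\,|\,{\pm1},\pm1,\pm1)$. Each half of any other row has sum zero, and is a multiple of $(1,\omega,\omega^2)$ or of $(1,\omega^2,\omega)$. Two such rows can be orthogonal only if they differ in type on both halves, or agree in type on both and form a real pair. At most two rows have the same type, and \eqref{eq:fourier} follows. The same description of the third row, together with Proposition \ref{prop:regular}, gives the last statement.
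\end{proof}

To describe the completions of $Y$, let $Y'$ be any $3\times6$ matrix with $YY'^\dagger=0$ and $Y'Y'^\dagger=6E$. Its columns $q_j$ satisfy $|q_j^\dagger q_l|=|p_j^\dagger p_l|$ for all $j,l$. The space
\[
V=\{C=C^\dagger:\ q_j^\dagger Cq_j=0\text{ for all }j\}
\]
consists of traceless matrices. By Lemma \ref{lem:split}, it has dimension three if $Y$ is not split. For a unit vector $x$, the row $x^\dagger Y'$ is flat precisely when $xx^\dagger-E/3\in V$. Hence the completions of $Y$, up to the order of the new rows, correspond to the planes of commuting matrices in $V$.

\begin{prop}\label{prop:unique}
Up to the order of the new rows, a regular triple has at most one completion in $M$.
\end{prop}

\begin{proof}
Suppose first that $Y$ is not split. Two different commuting planes in $V$ share a nonzero matrix, which must have a double eigenvalue. The two completions therefore share a row. The other two rows $r,r'$ of the first completion then have a flat combination $\alpha r+\beta r'$ with $\alpha\beta\neq0$. So $\re(\alpha\bar\beta\,r\bar r')$ is constant, and $r,r'$ are a real pair. By Lemma \ref{lem:real}, $Y$ also contains a real pair, which is a contradiction.

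Now let $Y=(F\,|\,DF)$ and $Y'=(F\,|\,{-DF})$, with the $\lambda_k$ not all equal. For a unit row vector $c$, the row $cY'$ is flat precisely when the numbers $t_k=c_k\bar c_{k+1}$ satisfy $\sum t_k=\sum t_k\lambda_k=0$. If $t=0$, then $c$ is a coordinate vector, and these vectors give \eqref{eq:fourier}. Otherwise no $c_k$ vanishes, and $t$ is a multiple of $(\lambda_1-\lambda_2,\lambda_2-\lambda_0,\lambda_0-\lambda_1)$ with $t_0t_1t_2>0$. Up to phases, this leaves at most three vectors, of the form $(c_k\omega^{mk})$.

None of these is orthogonal to a coordinate vector. They are mutually orthogonal only if the $|c_k|$ are equal, that is, only if the $\lambda_k$ are the three cube roots of unity. All triples with this property are equivalent. Hence at most one class of matrices arises as a second completion. The first three rows of $\Tao$ are split (see columns 1, 4 and 6), and $\Tao$ has no real pairs, so this class is that of $\Tao$.
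\end{proof}

\section{The completion of three rows}\label{sec:completion}

The proof of the following fact is given in Appendix 1.

\begin{prop}\label{prop:conn}
The manifold $X^\circ$ is connected.
\end{prop}

\begin{prop}\label{prop:exist}
Every triple has a completion in $M$.
\end{prop}

\begin{proof}
It will first be shown that the triples in some nonempty open set can be completed. For this step the column phases are retained. The matrix $W(Y)=Y^\dagger Y-3E$ belongs to the manifold of Hermitian matrices with eigenvalues $3,3,3,-3,-3,-3$. This is a Grassmannian of real dimension 18, and its symplectic form pulls back, on the set $YY^\dagger=6E$, to a multiple of the standard form of $\mathbb C^{18}$. The latter vanishes on the torus of flat matrices. Near a regular triple, the triples modulo row phases form a manifold of dimension 9, and by rigidity $W$ is an immersion on it. Its image is therefore Lagrangian. A triple $Y'$ completes $Y$ precisely when $W(Y')=-W(Y)$.

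Put $\nu_{jl}=|W_{jl}|^2-1$. For a set $J$ of three columns, with complement $J^c$, let
\[
h_J=\prod_{\{j,l\}\subset J}\nu_{jl}-\prod_{\{j,l\}\subset J^c}\nu_{jl}.
\]
For unit numbers,
\[
|r_1+r_2+r_3|^2-1=\frac{(r_1+r_2)(r_2+r_3)(r_3+r_1)}{r_1r_2r_3}.
\]
If $Y_J$ is the block of $Y$ in the columns $J$, the first product in $h_J$ thus equals the product of the nine $2\times2$ permanents of $Y_J$, divided by the squared product of its entries. This is invariant under transposition, so it also equals $\prod_{k<m}(|(Y_JY_J^\dagger)_{km}|^2-1)$. Since $Y_JY_J^\dagger+Y_{J^c}Y_{J^c}^\dagger=6E$, the function $h_J$ vanishes at $W(Y)$ for every triple $Y$. It also vanishes at $-W(Y)$.

Take $Y=(F\,|\,DF)$ and $Y'=(F\,|\,{-DF})$ with $D=\operatorname{diag}(1,1,i)$. Both are regular. Let $L$ be the image under $W$ of the triples near $Y$, and $L'$ the image under $-W$ of those near $Y'$. Both are Lagrangian and $h_J$ vanishes on both, so its Hamiltonian field is tangent to both. The local flow therefore preserves $L\cap L'$. Up to a constant factor, this flow is
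\[
\dot W=i[G,W],\qquad G_{jl}=\frac{\partial h_J}{\partial\nu_{jl}}W_{jl}.
\]
Label the columns $0,1,2,0',1',2'$. At $W(Y)$ the two diagonal $3\times3$ blocks vanish, and $W_{jl'}=s_{l-j}$, where
\[
s_0=2+i,\qquad s_1=(i-1)\omega^2,\qquad s_2=(i-1)\omega .
\]
For $J=\{0,1,l'\}$ one has $G_{01}=0$, $G_{0l'}=-\nu_{1l'}s_l$ and $G_{1l'}=-\nu_{0l'}s_{l-1}$, so that
\[
\dot W_{01}=i\,(|s_l|^2-|s_{l-1}|^2)\,s_l\bar s_{l-1}.
\]
For $l=0$ and $l=1$ this gives $-3i\omega^2(1+3i)$ and $3i\omega^2(1-3i)$, which are independent over $\mathbb R$. Varying $D$ and the column phases gives a submanifold of dimension 7, contained in $L\cap L'$, on which $W_{01}=0$. The two flows sweep it out to a manifold of dimension 9. Hence every triple near $Y$ can be completed.

The split triples form a closed set of dimension two, so by Proposition \ref{prop:conn} their complement in $X^\circ$ is connected. On this complement, $V$ has dimension three and depends analytically on $Y$. Every element of $\Lambda^2V$ is decomposable, so $Y$ can be completed precisely when the commutator, as a linear map on $\Lambda^2V$, has a kernel. This is expressed by the vanishing of minors. It holds on a nonempty open set, and therefore everywhere.

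Only finitely many triples extend to matrices equivalent to $\Tao$. Since $M$ is compact, every point of $X^\circ$ has a completion in $M$. Lemma \ref{lem:real} covers the remaining triples.
\end{proof}

Let $\pi:M\to X$ be the map that retains the first three rows.

\begin{thm}\label{thm:smooth}
$M$ is a compact, connected, real analytic manifold of dimension four, and every matrix in $M$ has defect 4. If the first three and the last three rows of $H\in M$ are regular triples, $\pi$ is a local diffeomorphism at $H$.
\end{thm}

\begin{proof}
Suppose that both triples are regular, and let $d$ be the defect. Extend the six constraints on the first three rows to a maximal set of constraints with independent differentials at $H$. These define a manifold $\Sigma$ of dimension $d$ that contains $M$ near $H$, and $\pi$ extends to a map $\Sigma\to X$. By rigidity of the last three rows, this map is an immersion at $H$, so $d\le4$.

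If $Y_n\to\pi(H)$, the $Y_n$ have completions in $M$. By compactness and Proposition \ref{prop:unique}, these converge to $H$ when their new rows are suitably ordered. So $\pi$ maps each neighbourhood of $H$ in $M$ onto a neighbourhood of $\pi(H)$. It follows that $d=4$, and that $M=\Sigma$ near $H$.

Every $H$ can be brought into this situation. If a triple in $H$ is equivalent to $(F\,|\,F)$, then $H$ has a real pair of columns. So if $H$ has no real pairs, all its triples are regular. Otherwise, after a transposition if necessary, $H$ has the form \eqref{eq:fourier}. Interchanging the rows of one real pair changes the sign of one $d_k$, so the $\lambda_k$ may be assumed not all equal, and both halves are then regular.

It remains to prove connectedness. The set $\pi^{-1}(X^\circ)$ is dense, since its complement has dimension at most two. Its quotient by the permutations of the last three rows is homeomorphic to the connected space $X^\circ$. Hence $M$ has at most six components, and the row group $\Sym_6$ permutes them transitively. By transposition, so does the column group. Since the two actions commute, the row group acts through a quotient of order at most six, and thus through the sign. But the odd permutation that interchanges the halves of \eqref{eq:fourier} fixes a point of $M$. There is therefore only one component.
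\end{proof}

\section{The standard form}\label{sec:standard}

From now on the columns are labelled $(a,\pm)$ with $a\in\mathbb Z_3$. The rows are divided into two \emph{halves}, each labelled by $k\in\mathbb Z_3$. Let $\delta=(\delta_{ka})$ be a real array such that
\begin{equation}\label{eq:ineq}
\sum_a|\delta_{ka}|<\frac\pi2\qquad\text{for each }k.
\end{equation}
For fixed $k$, any two of the numbers $\cos^2\delta_{ka}$ have sum greater than 1. The numbers $\cos\delta_{ka}$ are therefore the sides of an acute triangle. Let $\alpha_{ka}$ be the angle opposite to $\cos\delta_{ka}$. The ratio $\cos\delta_{ka}/\sin\alpha_{ka}$ is independent of $a$. It exceeds 1, since otherwise the angle sum would be at least $\sum_a(\pi/2-|\delta_{ka}|)>\pi$. Hence
\begin{equation}\label{eq:alpha}
\alpha_{ka}<\frac\pi2-|\delta_{ka}|.
\end{equation}
Because the triangle closes,
\[
u_k=\big(e^{\pm i\delta_{k0}},\ -e^{-i\alpha_{k2}\pm i\delta_{k1}},\ -e^{i\alpha_{k1}\pm i\delta_{k2}}\big)
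\]
is a hexagon. The entrywise product $u_0u_1u_2$ equals 1 if
\begin{equation}\label{eq:closing}
\sum_k\delta_{ka}=0,\qquad\sum_k\alpha_{ka}=\pi\qquad\text{for each }a.
\end{equation}
In that case the rows $1$, $u_0$, $u_0u_1$ form a triple $Y(\delta)$, which will be called \emph{standard}. Summing \eqref{eq:alpha} over $k$ gives $\sum_k|\delta_{ka}|<\pi/2$, and so $|\delta_{ka}|<\pi/4$. In particular the triangles do not degenerate on the closure of the set of standard triples, and $\delta$ is a smooth function on a neighbourhood of this closure.

\begin{lem}\label{lem:standard}
The standard triples form an open subset of $X$, and their row ratios have no opposite entries. At a boundary point of this set, equality holds in \eqref{eq:ineq} for some $k$, and $u_k$ has opposite entries. Every triple in the closure is regular, except $Y(0)$.
\end{lem}

\begin{proof}
A triple near $Y(\delta)$ has row ratios of the form $e^{i(m_{ka}\pm\delta'_{ka})}$, with $\delta'$ near $\delta$. Orthogonality forces the differences of the $m_{ka}$ to be the exterior angles of the triangles of $\delta'$. The product of the three ratios is 1, which forces \eqref{eq:closing}. This proves openness.

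The midpoints of the pairs $a$ and $a+1$ in $u_k$ are separated by the angle $\alpha_{ka}+\alpha_{k,a+1}$. The largest separation between their entries is obtained by adding $|\delta_{ka}|+|\delta_{k,a+1}|$. By \eqref{eq:alpha} it is less than $\pi$. When equality holds in \eqref{eq:ineq}, it also holds in \eqref{eq:alpha}, and the separation is $\pi$.

A real pair of rows would require some $|\delta_{ka}|=\pi/2$. A triple equivalent to $(F\,|\,F)$ has either $\delta=0$ or $\sum_a|\delta_{ka}|\ge2\pi/3$. Proposition \ref{prop:regular} gives the last statement.
\end{proof}

The next lemma uses a monotonicity property of angles that is familiar from circle packings \cite{CdV}.

\begin{lem}\label{lem:field}
Near the closure of the standard triples, with $Y(0)$ removed, there is a smooth vector field on $X$ of the form
\[
\dot\delta_{ka}=\kappa_a\delta_{ka},\qquad\kappa_a>0,\qquad\kappa_0+\kappa_1+\kappa_2=1.
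\]
\end{lem}

\begin{proof}
No column of $\delta$ vanishes. Indeed, if $\delta_{ka}=0$ for all $k$, then $\alpha_{ka}$ is the largest angle in each of the three triangles. By \eqref{eq:closing} they are all equilateral, and $\delta=0$. Each column, having sum zero, thus has at least two nonzero entries.

Multiply column $b$ by $e^{\tau_b}$. In a triangle with sides $l_a$, the law of cosines gives $\partial\alpha_a/\partial\log l_b=-\cot\alpha_c$, where $a,b,c$ are distinct. Hence
\[
\frac{\partial}{\partial\tau_b}\sum_k\alpha_{ka}=\sum_k\delta_{kb}\tan\delta_{kb}\,\cot\alpha_{kc}\qquad(a\ne b).
\]
On the closure all terms are nonnegative. For some $k$ both $\delta_{kb}$ and $\delta_{kc}$ are nonzero, and then $\alpha_{kc}<\pi/2$, so the sum is positive. The $3\times3$ matrix of these derivatives thus has positive off-diagonal entries. Its columns sum to zero, since the sum of all nine angles is constant. By the Perron--Frobenius theorem its kernel is spanned by a positive vector $\kappa$, which depends smoothly on $\delta$. The resulting field preserves \eqref{eq:closing}.
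\end{proof}

Let $T\subset M$ be the two-dimensional torus of Fourier matrices $\Phi(z)$, whose entries are
\[
\omega^{ka}\ \text{ in the first half},\qquad\pm z_a\omega^{ka}\ \text{ in the second half}.
\]
Here $z=(z_0,z_1,z_2)$ is flat and is taken modulo a common phase. Up to column phases, both halves equal $Y(0)$.

Consider the open set of $H\in M$ in which no ratio of two rows of the first half has opposite entries. The second half defines the same set. For if the ratio of two columns has an opposite pair within one half, it consists of three opposite pairs, one of which lies within the other half. Let $N$ be the component of this open set that contains $T$. Then $\partial N\subset K$, and by Lemma \ref{lem:standard} both halves are standard throughout $N$.

On $\overline N$, let $\delta$ refer to the first half. Orthogonality of the columns $(a,+)$ and $(a,-)$ shows that
\begin{equation}\label{eq:f}
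f=\sum_a\Big|\sum_kH_{k,(a,+)}\bar H_{k,(a,-)}\Big|^2=9+2\sum_{k,a}\cos2\delta_{ka}
\end{equation}
has the same value for both halves. If $f=27$, both halves equal $Y(0)$ up to column phases, and $H\in T$. Hence both halves are regular on $\overline N\setminus T$.

It is shown in Appendix 2 that the normal bundle of $T$ is trivial, with a complex fibre coordinate $\zeta$ in which $f=27-216|\zeta|^2$ to second order. It is also shown there that the following elements of $\Gamma$ preserve $T$ and act on the normal bundle as indicated.
\[
\begin{array}{llll}
\text{(a)}&\text{interchange }(b,+),(b,-)&z_b\to-z_b&\zeta\to-\zeta\\
\text{(b)}&k\to k+1\text{ in one half}&z_a\to\omega^{\mp a}z_a&\zeta\to\omega^2\zeta\\
\text{(c)}&a\to a+1&z_a\to z_{a+1}&\zeta\to\zeta\\
\text{(d)}&k\to-k,\ a\to-a&z_a\to z_{-a}&\zeta\to\bar\zeta\\
\text{(e)}&\text{interchange the halves}&z_a\to\bar z_a&\zeta\to\zeta\\
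\text{(f)}&k\to-k,\text{ conjugate}\quad&z_a\to\bar z_a\quad&\zeta\to-\bar\zeta
\end{array}
\]
In (b), the upper sign refers to the first half. In (d) and (f), both halves are reversed. Let $\Gamma_0$ be the group generated by these elements. It preserves $N$ and $f$.

\begin{prop}\label{prop:bundle}
There is a $\Gamma_0$-equivariant homeomorphism from $\overline N$ onto $T\times\{|\zeta|\le1\}$ that maps $\partial N$ onto $T\times\{|\zeta|=1\}$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:smooth}, the field of Lemma \ref{lem:field} lifts to a field $\xi$ near $\overline N\setminus T$. By \eqref{eq:f}, $f$ decreases strictly along $\xi$. The backward flow shrinks the columns of $\delta$, at a bounded exponential rate. It therefore preserves $N\setminus T$, and by continuity $\overline N\setminus T$. The fields $g_*\xi$, $g\in\Gamma_0$, have the same two properties. Their sum $\Xi$ is $\Gamma_0$-invariant.

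At a point of $\partial N$, some function $\sigma=\sum_a\pm\delta_{ka}$ equals $\pi/2$, while $\sigma\le\pi/2$ on $\overline N$. At this point $\xi\sigma>0$. Furthermore $(g_*\xi)\sigma\ge0$, since the backward flow of $g_*\xi$ stays in $\overline N$. Hence a trajectory of $\Xi$ leaves $\overline N$ immediately after it meets $\partial N$.

For small $\varepsilon$, the set $B=\{f\ge27-\varepsilon\}\cap N$ is equivariantly diffeomorphic to the normal disc bundle of $T$, by the equivariant Morse--Bott lemma \cite{Wasserman}. Outside $B$, the derivative $\Xi f$ is negative and bounded away from zero. So every trajectory that starts on $\partial B$ reaches $\partial N$, after a time that depends continuously on the starting point, and every point of $N\setminus B$ lies on exactly one such trajectory. These trajectory segments form a compact set, and hence fill out the closure of $N\setminus B$. Thus $\overline N$ is obtained from $B$ by attaching an invariant collar.
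\end{proof}

\section{The four-parameter family}\label{sec:family}

The components of $M\setminus K$ will be called \emph{chambers}. The first of the following two lemmas is the usual argument for reflection groups acting on manifolds \cite{Davis}.

\begin{lem}\label{lem:chambers}
If the closures of two chambers contain $H$, some element of $\Gamma$ that fixes $H$ maps one chamber onto the other. The group $\Gamma$ permutes the chambers transitively.
\end{lem}

\begin{proof}
Choose coordinates near $H$ in which its stabilizer acts by orthogonal matrices. By Corollary \ref{cor:K}, $K$ is locally a union of fixed subspaces of involutions, and by Theorem \ref{thm:K} these are proper subspaces. Those of codimension two or more do not disconnect anything. The others form an invariant set of mirrors, and the reflections in them permute the complementary cones transitively. This proves the first statement. It follows that the closures of the chambers in one orbit have an open and closed union, which is all of $M$.
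\end{proof}

Since $\partial N\subset K$, a chamber that meets $N$ is contained in $N$.

\begin{lem}\label{lem:overlap}
If $g\in\Gamma$ and some chamber lies in both $N$ and $gN$, then $g\in\Gamma_0$.
\end{lem}

\begin{proof}
By transitivity, it is enough to treat one chamber. Take one that contains a matrix $H$ very close to $T$. Since $H\in gN$, its rows fall into two triples, and its columns into three pairs, with the following property: in the ratio of two rows of the same triple, the angles between paired entries add up to less than $\pi$.

Each triple contains two rows from the same half. Their ratio is close to $(1,1,\omega,\omega,\omega^2,\omega^2)$ or its conjugate, so the pairing of columns must be the original one. For rows from different halves, the three angles are all close to $\pi$. So the two triples are the two halves.

Thus $g$ belongs to the group, of order $72\cdot48\cdot2=6912$, that preserves the division into halves and the division into pairs. Each element of this group is an element of $\Gamma_0$ followed by $k\to-k$ in neither, one or both of the halves. In the ratios $u_k$ of a standard triple, the pairs $a=0,1,2$ occur counterclockwise, and the substitution $k\to-k$ reverses this order. Hence $g\in\Gamma_0$.
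\end{proof}

The proof also shows that $\Gamma_0$ has order $6912/4=1728$.

\begin{prop}\label{prop:quotient}
The natural map $\overline N/\Gamma_0\to M/\Gamma$ is a homeomorphism, and the stabilizer of any point of $N$ is contained in $\Gamma_0$.
\end{prop}

\begin{proof}
The set $\overline N$ is a union of closures of chambers, so the map is onto by Lemma \ref{lem:chambers}. Let $H$ and $gH$ lie in the closures of the chambers $\mathcal C,\mathcal C'\subset N$. There is an $h$ that fixes $H$ and maps $\mathcal C$ onto $g^{-1}\mathcal C'$. Then $gh\in\Gamma_0$ by Lemma \ref{lem:overlap}, and $ghH=gH$. The map is thus a continuous bijection between compact Hausdorff spaces. If $H\in N$ and $gH=H$, then $\mathcal C$ and $g\mathcal C$ both lie in $N$, so that $g\in\Gamma_0$.
\end{proof}

The quotient can now be read off from the list (a)--(f). Three elements fix $z$: the product $\rho$ of the three interchanges (a), the product of the two shifts (b), and (e)(f). They send $\zeta$ to $-\zeta$, $\omega\zeta$ and $-\bar\zeta$. These maps generate a dihedral group $G_2$ of order 12, which contains every action on $\zeta$ in the list. Its fundamental domain is the sector
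\[
\Delta_2:\qquad|\zeta|\le1,\qquad0\le\arg\zeta\le\pi/6,
\]
which will be regarded as a triangle.

Let $G_1$ be the group induced on $T$, and write $z_a=e^{ix_a}$, with $x$ taken modulo $(1,1,1)$. The elements (a) and (b) generate the translations by $\frac\pi3(n_0,n_1,n_2)$, where the $n_a$ are integers with sum zero. With (c) and (d) they give the group generated by the reflections in the lines $x_a-x_b\in\frac\pi3\mathbb Z$, whose fundamental domain is an equilateral triangle. The inversion $x\to-x$ cuts this domain in half. So $G_1$ is a reflection group of order 144, with fundamental domain
\[
\Delta_1:\qquad0\le x_0-x_1\le x_1-x_2,\qquad x_0-x_2\le\pi/3 .
\]
It follows that $\Gamma_0$ acts on $T\times\{|\zeta|\le1\}$ as $G_1\times G_2$. Since $144\cdot12=1728$, the action is faithful. This leads to the main result.

\begin{thm}\label{thm:main}
Let $M$ be the set of dephased complex Hadamard matrices of order 6 that are not equivalent to $\Tao$.
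\begin{enumerate}
\item[(i)] Modulo equivalence and complex conjugation, $M$ is homeomorphic to the product of triangles $\Delta_1\times\Delta_2$. A matrix is equivalent to its conjugate if, and only if, it lies over the boundary.
\item[(ii)] The $H_2$-reducible matrices are exactly those that lie over four of the six facets. The matrices over the fifth facet are equivalent to matrices $(U\,|\,\bar U)$, with $U$ of size $6\times3$, and those over the sixth are equivalent to transposes of such matrices.
\item[(iii)] Modulo equivalence alone, $M$ is homeomorphic to the sphere $S^4$, on which conjugation acts as the reflection in an equator.
\end{enumerate}
The space of all equivalence classes is the disjoint union of this sphere and the class of $\Tao$.
\end{thm}

\begin{proof}
Propositions \ref{prop:bundle} and \ref{prop:quotient} give $M/\Gamma\cong\Delta_1\times\Delta_2$. They also show that the stabilizer of a point with $|\zeta|<1$ is generated by the reflections in the facets through it. In particular it is trivial over the interior. The facet $|\zeta|=1$ lies in $K$, and its points are fixed by antilinear elements, by Corollary \ref{cor:K}. Each of the other five facets is fixed by a conjugate in $\Gamma_0$ of one of the following four reflections.
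\[
\begin{array}{lll}
\text{element}&\text{action}&\text{facets}\\[3pt]
\rho\,\text{(d)(e)(f)}\quad&z_a\to z_{-a}\quad&x_0=x_1,\quad x_0-x_2=\pi/3\\
\rho\,\text{(e)(f)}&\zeta\to\bar\zeta&\arg\zeta=0\\
\rho\,\text{(d)(f)}&z_a\to\bar z_{-a}&x_0+x_2=2x_1\\
\text{(e)(f)}&\zeta\to-\bar\zeta&\arg\zeta=\pi/6
\end{array}
\]
All four are antilinear, which proves (i).

The first two reflections interchange the halves, and they interchange the columns $(0,+)$ and $(0,-)$. At $\Phi(z)$, the ratio of two rows from different halves has opposite entries in these columns. So the sign in the proof of Corollary \ref{cor:K} is negative on $T$, and by continuity on the whole of the three facets concerned. Together with $|\zeta|=1$, this gives four facets in $K$.

The third reflection moves no row, and it interchanges the columns in three pairs. For a matrix fixed by it, the row phases in the equivalence can be absorbed by taking square roots. The columns can then be rescaled to form three conjugate pairs, giving $(U\,|\,\bar U)$. The fourth reflection moves no column, and it gives the transposed form in the same way. At a point on none of the first four facets, the only antilinear elements of the stabilizer are reflections of these last two kinds. By Corollary \ref{cor:K} such a point is not in $K$. This proves (ii).

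By (i), the map $M/(\Sym_6\times\Sym_6)\to\Delta_1\times\Delta_2$ is one-to-one over the boundary, and is a double covering over the interior. The interior is simply connected, so there are two sheets, and conjugation interchanges them. The closure of each sheet is compact and maps bijectively onto $\Delta_1\times\Delta_2$. The space is therefore the union of two four-dimensional balls glued along their boundary by the identity, which proves (iii).
\end{proof}

\section{Special cases}

The Fourier family $T$ is the two-dimensional face $\zeta=0$. Away from it, three rows are enough to specify a matrix, and Theorem \ref{thm:K} extends as follows.

\begin{cor}
Every complex Hadamard matrix of order 6 that is not equivalent to $\Tao$ is equivalent to one whose first three rows are $Y(\delta)$, where $\delta$ satisfies \eqref{eq:closing} and
\[
|\delta_{ka}|\le\pi/4,\qquad\sum_a|\delta_{ka}|\le\pi/2 .
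\]
Conversely, every such $Y(\delta)$ has a completion in $M$. If $\delta\neq0$, it is unique up to the order of the new rows.
\end{cor}

\begin{proof}
Since $\Gamma_0$ contains antilinear elements, Proposition \ref{prop:quotient} shows that every class in $M$ meets $\overline N$. The converse follows from Propositions \ref{prop:exist} and \ref{prop:unique}, since the proof of regularity in Lemma \ref{lem:standard} uses only the displayed inequalities.
\end{proof}

A matrix $(U\,|\,\bar U)$ is evidently equivalent to its conjugate. Theorem \ref{thm:main} therefore gives a complete list of the self-conjugate classes.

\begin{cor}
A complex Hadamard matrix $H$ of order 6 is equivalent to $\bar H$ if, and only if, $H\sim\Tao$, or $H$ is $H_2$-reducible, or one of $H$ and $H^T$ is equivalent to a matrix $(U\,|\,\bar U)$. Each of the last two forms contains a three-parameter family of classes that are not $H_2$-reducible. If $H$ is not equivalent to $\bar H$, no nontrivial permutation of rows and columns fixes its dephased form.
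\end{cor}

The matrices not covered by Theorem \ref{thm:K} also have a simple description.

\begin{cor}
Apart from that of $\Tao$, the classes that are not $H_2$-reducible form a space homeomorphic to $\mathbb R^4$.
\end{cor}

\begin{proof}
Removing the four facets in $K$ removes two closed sides from each triangle. What remains is a product of two closed half-planes, which is homeomorphic to a closed half-space of $\mathbb R^4$. The space in question is its double.
\end{proof}

\section{Summary and outlook}

The equivalence classes of complex Hadamard matrices of order 6 have been shown to form a four-sphere and an isolated point. The dephased matrices over the sphere form a smooth manifold, tiled by copies of a product of two triangles, and Karlsson's family supplies four of the six walls of the tile.

The homeomorphism with $\Delta_1\times\Delta_2$ is obtained from a flow, and is not given in closed form. The corner reconstruction of \cite{CT1,CT2} does give formulas, but it is many-to-one. It would be useful to have four explicit coordinates on the tile that combine the two advantages.

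\section*{Appendix 1: Connectedness of the regular triples}

Write the rows of a triple as $1,u,v$, and let $\varpi$ send it to $u$ in the space $P$ of hexagons modulo a common phase. The space $P$ is connected. It is a three-dimensional manifold except at the ten real hexagons, near which it is a cone over a torus \cite{KM}. Let $P_0\subset P$ consist of the real hexagons and those formed by two equilateral triangles. It has dimension one, so $P\setminus P_0$ is connected. By Proposition \ref{prop:regular} and the proof of Lemma \ref{lem:real}, every triple with $u\notin P_0$ is regular.

\begin{lem}\label{lem:open}
The map $\varpi$ is open at every triple with $u\notin P_0$.
\end{lem}

\begin{proof}
The constraints on $v$ are $\sum v_j=\sum\bar u_jv_j=0$. Replace $v_j$ by $v_je^{it_j}$. If the differential in $t$ has rank four, the implicit function theorem applies. Otherwise there is a pair $(\beta,\gamma)\ne0$ such that all $\ell_j=(\beta+\gamma\bar u_j)v_j$ are real. Neither coefficient vanishes, since there is no real pair of rows. By rescaling, and changing the phases of $u$ and $v$, one may take $\beta=1$ and $\gamma>0$. Then
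\begin{equation}\tag{A.1}\label{eq:ell}
\sum\ell_j=0,\qquad\ell_j^2=1+\gamma^2+2\gamma\re u_j,\qquad\sum\ell_j^2=6(1+\gamma^2).
\end{equation}

In the cases that occur below, the rank is three. The equations $\sum v_j=0$ and $\im\sum\bar u_jv_j=0$ then define a manifold $\mathcal V$ of values of $t$, which varies continuously with $u$. Its tangent space at $t=0$ is the kernel $Z$ of the differential. For the given $u$, the remaining equation is
\[
h(t)=\sum\ell_j\cos t_j=0 .
\]
If $h$ takes both signs on $\mathcal V$ arbitrarily near $t=0$, the intermediate value theorem gives a nearby solution for every nearby $u$, and the lemma follows. This is the case if $q(t)=\sum\ell_jt_j^2$ is indefinite on $Z$.

\smallskip\noindent\emph{The case $\gamma=1$.} Here $v_j^2=u_j$ whenever $u_j\ne-1$. At most two entries of $u$ equal $-1$, and the constraints show that the corresponding $v_j$ have a purely imaginary sum. If there is at most one such entry, or if there are two with equal $v_j$, then $v^2=u$ throughout. In that case $\sum v_j=\sum v_j^2=0$, the $v_j$ are the roots of a polynomial $x^6+bx^3+c$, and $u\in P_0$. If there are two with opposite $v_j$, then $v$ consists of three opposite pairs, and again $u\in P_0$.

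There remains the possibility that $u_1=u_2=-1$, with $v_1,v_2$ independent over $\mathbb R$. Then $\ell_1=\ell_2=0$, and the other four $\ell_j$ are nonzero, with $|\ell_j|\le2$. Two of them are positive and two negative, since otherwise $\sum\ell_j^2\le8$, contrary to \eqref{eq:ell}. The kernel is given by $\sum t_jv_j=0$, which determines $t_1$ and $t_2$, and by $\sum t_j\ell_j=0$. So the rank is three, and $q$ is indefinite on $Z$.

\smallskip\noindent\emph{The case $\gamma\ne1$.} Now $v_j=(1+\gamma u_j)/\ell_j$, and
\[
Z=\Big\{t:\ \sum t_j/\ell_j=0,\ \ \sum t_ju_j/\ell_j=0\Big\}.
\]
The rank is three, since $u$ takes at least three values. The constant vector lies in $Z$, so that
\begin{equation}\tag{A.2}\label{eq:recip}
\sum1/\ell_j=0,\qquad\sum u_j/\ell_j=0 .
\end{equation}

Three of the $\ell_j$ are positive and three negative. To see this, note that the product $(\sum|\ell_j|)(\sum1/|\ell_j|)$ has the same value for the positive as for the negative terms. A division into five and one is thus impossible, by the Cauchy--Schwarz inequality. In a division into four and two, the two absolute values $l\ge l'$ satisfy $(l+l')(1/l+1/l')\ge16$, so $l>13l'$. Then $\sum\ell_j^2\le2(l+l')^2<3l^2\le3(1+\gamma)^2$, contrary to \eqref{eq:ell}.

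Thus $q$ has signature $(3,3)$. Suppose that it is semidefinite on $Z$. It is then semidefinite on the $q$-orthogonal complement of $Z$, which contains $x=(\ell_j^{-2})$ and $y=(\ell_j^{-2}\im u_j)$. From
\[
4\gamma^2(\im u_j)^2=-\ell_j^4+2(1+\gamma^2)\ell_j^2-(1-\gamma^2)^2
\]
one obtains $4\gamma^2q(y)=-(1-\gamma^2)^2q(x)$. Hence $q(x)=\sum\ell_j^{-3}=0$. All odd elementary symmetric functions of the $1/\ell_j$ now vanish, so the indices fall into pairs $j,j^*$ with $\ell_{j^*}=-\ell_j$.

By \eqref{eq:ell}, $u_{j^*}$ is $u_j$ or $\bar u_j$. Since $u\notin P_0$, the entries are not equal in all three pairs, and by \eqref{eq:recip} they differ in at least two. These two pairs are conjugate, and $\sum\im u_j=0$ shows that the third is conjugate as well. So $u_{j^*}=\bar u_j$ and $v_{j^*}=-\bar v_j$ for all $j$.

The involution $t_j\to-t_{j^*}$ therefore preserves $\mathcal V$ and changes the sign of $h$. So $h$ takes both signs, unless it vanishes identically near $t=0$. In that event, the solutions $v$ modulo phase form a surface on which the rank is everywhere three. Each of its points is determined by a complex value $\gamma'$ of $\gamma/\beta$ near $\gamma$, and by \eqref{eq:recip}
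\[
\sum_j\frac{\operatorname{sign}\ell_j}{|1+\gamma'\bar u_j|}=0 .
\]
This holds for a set of $\gamma'$ of positive area, and so identically. The singularities at $\gamma'=-u_j$ must cancel. Each value of $u$ then occurs an even number of times, and $u\in P_0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conn}]
Let $X_1$ be a component of $X^\circ$. Each fibre of $\varpi$ is a proper analytic subset of the space of hexagons $v$, and has dimension at most two. So $\varpi^{-1}(P_0)$ has dimension at most three, and $\varpi(X_1)\setminus P_0$ is nonempty. This set is open by Lemma \ref{lem:open}. It is closed in $P\setminus P_0$, since $X$ is compact and all triples over $P\setminus P_0$ are regular. Hence $X_1$ meets every fibre over $P\setminus P_0$, and it is enough to find one connected fibre.

Take $u=(1,1,-1,-1,i,-i)$, and normalize $v$ so that $v_5=\bar v_6=e^{i\theta}$. The constraints become
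\[
v_1+v_2=-\cos\theta-\sin\theta,\qquad v_3+v_4=-\cos\theta+\sin\theta .
\]
Each sum has modulus less than 2, and when it is nonzero it determines its two terms up to order. This gives four closed curves. Where one of the sums vanishes, its terms run through a circle of opposite pairs, which joins the two orders. The fibre is therefore connected.
\end{proof}

\section*{Appendix 2: The normal bundle of the Fourier family}

Multiply the entry of $\Phi(z)$ in row $k$ and column $(a,\pm)$ by $e^{i(\varphi_{ka}\pm\psi_{ka})}$ in the first half, and by $e^{i(\varphi'_{ka}\pm\psi'_{ka})}$ in the second. To first order, orthogonality within the first half says that $\varphi_{ka}-\varphi_{la}$ is independent of $a$, and likewise for $\varphi'$. So $\varphi$ and $\varphi'$ amount to row phases, column phases and a change of $z$. Orthogonality between the halves gives
\[
\sum_a\bar z_a\,\omega^{(k-l)a}(\psi_{ka}-\psi'_{la})=0\qquad\text{for all }k,l .
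\]
Write $\psi_{ka}=c_a+\eta_a\omega^k+\bar\eta_a\omega^{-k}$, and similarly for $\psi'$. Comparing the coefficients of the nine characters of $(k,l)$ gives $c_a=c'_a$, which is a change of column phases, together with
\[
\bar z_a\eta_a=\bar z_{a+1}\eta'_{a+1},\qquad z_a\eta_a=z_{a-1}\eta'_{a-1}.
\]
The general solution is
\[
\eta_a=\zeta\,\frac{z_{a-1}}{z_{a+1}},\qquad\eta'_a=\zeta\,\frac{z_{a+1}}{z_{a-1}},\qquad\zeta\in\mathbb C .
\]
Thus $\zeta$ is a global coordinate on the normal planes of $T$. Since $\delta_{ka}=\psi_{k+1,a}-\psi_{ka}$, one has $\sum_{k,a}\delta_{ka}^2=54|\zeta|^2$, and \eqref{eq:f} gives $f=27-216|\zeta|^2$ to second order.

The actions on $z$ listed in Section \ref{sec:standard} are read off from $\Phi(z)$ after restoring the first half by column phases. The actions on $\eta$ are as follows. The element (a) changes the sign of $\eta_b$, and (b) multiplies $\eta$ or $\eta'$ by $\omega$. The elements (c), (d), (e) and (f) replace $\eta_a$ by $\eta_{a+1}$, $\bar\eta_{-a}$, $\eta'_a$ and $-\bar\eta_a$, respectively. Substitution in $\zeta=\eta_az_{a+1}/z_{a-1}$ gives the stated actions on $\zeta$.

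\begin{thebibliography}{99}

\bibitem{Bengtsson} I. Bengtsson, W. Bruzda, \AA. Ericsson, J.-\AA. Larsson, W. Tadej and K. \.Zyczkowski, Mutually unbiased bases and Hadamard matrices of order six, J. Math. Phys. 48 (2007), 052106.

\bibitem{BZ1} A. Bondal and I. Zhdanovskiy, Orthogonal pairs and mutually unbiased bases, J. Math. Sci. 216 (2016), 23--40.

\bibitem{BZ2} A. Bondal and I. Zhdanovskiy, Symplectic geometry of unbiasedness and critical points of a potential, Adv. Stud. Pure Math. 83 (2019), 1--18.

\bibitem{CT1} M. C\'ardenes Wuttig and J. Tindall, A complete classification of complex Hadamard matrices of order six, arXiv:2608.18053 (2026).

\bibitem{CT2} M. C\'ardenes Wuttig and J. Tindall, Using topology to reveal all mutually unbiased bases in dimension six, arXiv:2611.06917 (2026).

\bibitem{CdV} Y. Colin de Verdi\`ere, Un principe variationnel pour les empilements de cercles, Invent. Math. 104 (1991), 655--669.

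\bibitem{Davis} M. W. Davis, The Geometry and Topology of Coxeter Groups, Princeton University Press, 2008.

\bibitem{Haagerup} U. Haagerup, Orthogonal maximal abelian $*$-subalgebras of the $n\times n$ matrices and cyclic $n$-roots, in: Operator Algebras and Quantum Field Theory (Rome, 1996), International Press, 1997, 296--322.

\bibitem{KM} M. Kapovich and J. Millson, On the moduli space of polygons in the Euclidean plane, J. Differential Geom. 42 (1995), 133--164.

\bibitem{K1} B. R. Karlsson, $H_2$-reducible complex Hadamard matrices of order 6, Linear Algebra Appl. 434 (2011), 239--246.

\bibitem{K2} B. R. Karlsson, Three-parameter complex Hadamard matrices of order 6, Linear Algebra Appl. 434 (2011), 247--258.

\bibitem{Skinner} A. J. Skinner, V. A. Newell and R. Sanchez, Unbiased bases (Hadamards) for six-level systems: four ways from Fourier, arXiv:0810.1761.

\bibitem{Sz} F. Sz\"oll\H{o}si, Complex Hadamard matrices of order 6: a four-parameter family, J. London Math. Soc. 85 (2012), 616--632.

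\bibitem{TZ} W. Tadej and K. \.Zyczkowski, A concise guide to complex Hadamard matrices, Open Syst. Inf. Dyn. 13 (2006), 133--177.

\bibitem{Tao} T. Tao, Fuglede's conjecture is false in 5 and higher dimensions, Math. Res. Lett. 11 (2004), 251--258.

\bibitem{Wasserman} A. G. Wasserman, Equivariant differential topology, Topology 8 (1969), 127--150.

\end{thebibliography}

\end{document}
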